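\documentclass[a4paper,twoside,11pt,reqno]{amsart}

\usepackage[headings]{fullpage}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rem}[defi]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{prop}[defi]{Proposition}
\newtheorem*{secconj}{Section conjecture}
\newtheorem*{selconj}{Selmer section conjecture}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}
\title{Kummer's Theorem for Selmer sections}
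\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Selmer section conjecture for the projective Fermat curve of regular prime exponent $\ell\geq 5$ over the cyclotomic field $\Q(\mu_\ell)$. More generally, we prove it over $k_0(\mu_\ell)$ if $\ell$ is inert in the totally real field $k_0$ and does not divide the class number of $k_0(\mu_\ell)$. The proof is an infinite descent on sections. It uses neither modularity nor the finiteness of any Mordell--Weil or Tate--Shafarevich group.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The \'etale fundamental group of a smooth, geometrically connected, hyperbolic curve $V$ over a field $k$ of characteristic zero is an extension
\[1\to \pi_1(V_{\bar k})\to \pi_1(V)\to \Gal_k\to 1.\]
By a \textit{section} of $V/k$ we mean a splitting of this extension, up to conjugation by $\pi_1(V_{\bar k})$. A point $x\in V(k)$ gives a \textit{rational} section $s_x$, and a $k$-rational point at infinity gives a packet of \textit{cuspidal} sections. Sections of either kind are called \textit{geometric}.

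\begin{secconj}[Grothendieck \cite{Gro}]
Every section of a hyperbolic curve over a number field is geometric.
\end{secconj}

A section over a number field is \textit{Selmer} if it becomes geometric over every completion. The global part of Grothendieck's problem is the following.

\begin{selconj}
Every Selmer section of a hyperbolic curve over a number field is geometric.
\end{selconj}

The real section conjecture is known \cite[Corollary 3.13]{Moc}, and a recent preprint of OpenAI \cite[Theorem 1.1]{OAI} proves that every section of a proper curve of genus at least two over a finite extension of $\Q_p$ is rational. Granting this, the two conjectures are equivalent for proper curves.

Let $\ell\geq5$ be a prime and consider the Fermat curve
\[F_\ell\colon X^\ell+Y^\ell+Z^\ell=0.\]
Its $3\ell$ points with $XYZ=0$ are called \textit{trivial}, and we write $V_\ell$ for their complement. Steklov \cite{Ste} proved that every Selmer section of $V_\ell/\Q$ is cuspidal if $\ell\geq 7$. Zhou \cite{Zho} extended the method to the projective Fermat curves over $\Q$. Both proofs use Serre's modularity conjecture to reach a modular curve. They conclude with Stoll's theorem \cite[Theorem 8.6]{Sto} on curves mapping to an abelian variety with finite Mordell--Weil and Tate--Shafarevich groups. Both steps depend on the base field being $\Q$.

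The classical base field for the Fermat equation is $\Q(\mu_\ell)$. By the theorem of Kummer \cite{Kum}, completed by Hilbert \cite{Hil}, all points of $F_\ell$ over this field are trivial if $\ell$ is regular. We prove the corresponding statement for sections, over a larger class of fields.

\begin{theoremA}[see Theorem \ref{thm:main}]
Let $\ell\geq 5$ be a prime and $k_0$ a totally real number field in which $\ell$ is inert. Assume that $\ell$ does not divide the class number of $k=k_0(\mu_\ell)$. Then every Selmer section of $F_\ell/k$ is the section of a trivial point.
\end{theoremA}

For $k_0=\Q$ the hypothesis says that $\ell$ is regular. Theorem A implies the Selmer section conjecture over every subfield of $k$, for $F_\ell$, for $V_\ell$ and for every curve covering $F_\ell$, see Corollary \ref{cor:covers}. Together with \cite{OAI}, it gives Grothendieck's section conjecture for $F_\ell/k$. For regular $\ell$ it also recovers the theorems of Steklov and Zhou without modular forms.

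The method applies to Fermat curves with a coefficient as well.

\begin{theoremB}[see Theorem \ref{thm:twists}]
Let $\ell$, $k_0$ and $k$ be as in Theorem A and let $c\in k_0^\times$. Assume that at most $(\ell-5)/2$ primes $v\nmid \ell$ of $k$ satisfy $\ell\nmid v(c)$, and that neither $c$ nor $c/2$ is an $\ell$-th power in the completion of $k_0$ at $\ell$. Then the only Selmer section over $k_0$ of
\[X^\ell+Y^\ell=cZ^\ell\]
is the section of $[1:-1:0]$.
\end{theoremB}

For $k_0=\Q$ and fixed $c$, the bound on the number of primes holds for all large $\ell$, see Remark \ref{rem:rational}. For rational points, criteria of this type go back to D\'enes \cite{Den}.

These results fall well short of the general conjecture. The class number hypothesis is essential to our method, and it is not known that there are infinitely many regular primes.

\subsection{Recognizing a section at one place}
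A Selmer section of a proper curve has a local point $x_v$ at every finite place $v$. The general criteria for recognizing a section from its local points, due to Stoll \cite[Theorem 8.2]{Sto} and Porowski \cite{Por1,Por2}, need information at infinitely many places. Theorems A and B rest on a criterion which asks only for a congruence at one place.

Consider the following condition on a number field $k$.
\begin{itemize}
\item[(R)] The field $k$ contains $\mu_\ell$, has exactly one prime $\lambda$ above $\ell$, and has class number prime to $\ell$.
\end{itemize}
For regular $\ell$, it holds for all the fields $\Q(\mu_{\ell^n})$, see \cite[Corollary 10.5]{Was}. Let $\nu$ be the valuation at $\lambda$, normalized by $\nu(\ell)=\ell-1$.

\begin{theoremC}[see Theorem \ref{thm:oneplace}]
Let $k$ satisfy \textup{(R)} and let $c\in k^\times$ be such that at most $(\ell-5)/2$ primes $v\nmid\ell$ satisfy $\ell\nmid v(c)$. Let $s$ be a Selmer section of $X^\ell-Y^\ell=cZ^\ell$ over $k$. If its local point $x_\lambda=[X:Y:Z]$ satisfies
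\[\nu(X/Y-1)>\ell+1,\]
then $s$ is the section of $[1:1:0]$.
\end{theoremC}

\subsection{Method of proof}
Kummer's descent produces a new solution of an equation $X^\ell-Y^\ell=cZ^\ell$ from a given one, by extracting $\ell$-th roots of quotients of the factors $X-aY$, $a\in\mu_\ell$. Geometrically, one lifts a point along an \'etale cover and then maps it to another twisted Fermat curve. Both operations make sense for Selmer sections. We use two such correspondences. The first is Kummer's, and it moves the $\lambda$-adic point away from $[1:1:0]$. The second moves it closer. It appears in the work of Kummer and Vandiver on the second case of Fermat's Last Theorem, see \cite[Chapter 9]{Was}, and Freitas, Kraus and Siksek \cite{FKS} use an analogue for $\ell=2$ to study unit equations.

The classical descents end because some positive integer keeps decreasing, such as $\nu(Z)$ or the number of prime factors of $Z$. For sections this fails. The local points may reduce to a trivial point at infinitely many places, and $x_\lambda$ may be equal to a trivial point while nothing is known at the other places. So the descent can go on forever.

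The new step is to show that a descent which goes on forever forces the section to be geometric. We run it along all available correspondences and reduce the resulting sections modulo a prime $v$ of degree one. The values of $X/Y$ form a finite set $U$, and each of Kummer's M\"obius transformations maps $U$ into the set of $\ell$-th powers of elements of $U$. By counting, $U$ is stable under a non-trivial translation and the $\ell$-th power map is injective on $U$. These two properties force $x_v$ to reduce to $[1:1:0]$. Since this holds at a set of places of density one, Theorem C follows.

It remains to show that $x_\lambda$ is close to a trivial point. Here we use Kummer's logarithmic derivatives, as in the first case of Fermat's Last Theorem. For other extensions of Kummer's method to rational points over larger fields, see \cite{HP,Kol}.

\subsection{Outline of the paper}
Section \ref{sec:selmer} collects the facts on Selmer sections that we need. Section \ref{sec:descent} sets up the descent and proves Theorem C. Section \ref{sec:fermat} contains the analysis at $\lambda$ and the proofs of Theorems A and B.

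\subsection*{Notation}
Throughout, $\ell\geq5$ is a prime and $\zeta$ is a primitive $\ell$-th root of unity. We put $\mu_\ell^*=\mu_\ell\setminus\{1\}$. Curves are smooth and geometrically connected. The letter $k$ denotes a number field. The letter $v$ denotes a finite place of $k$ and also its valuation, with value group $\Z$. The completion is $k_v$ and the residue field is $\F_v$. A bar over a point of $\P^1(k_v)$ denotes its reduction. If $v\nmid\ell$ and $\mu_\ell\subset k$, we identify $\mu_\ell$ with its image in $\F_v$.

\section{Selmer sections and their Kummer classes}\label{sec:selmer}
\subsection{Local points}
Let $V/k$ be a hyperbolic curve with smooth completion $C$, and let $s$ be a Selmer section of $V/k$. For each $v$, the base change of $s$ to $k_v$ is attached to a unique point $x_v\in C(k_v)$, which we call the \textbf{local point} of $s$ at $v$. Selmer sections and their local points are compatible with finite extensions of $k$ and with push-forward along non-constant morphisms of hyperbolic curves. If $s$ lifts to a finite \'etale cover, then the lift is Selmer and its local points lie above those of $s$, see \cite[Lemma 3.5]{Ste} or \cite[Lemma 2.1]{Zho}.

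We use the following consequence of \cite[Theorem 8.2]{Sto}.

\begin{prop}[{\cite[Corollary 5]{Sti}}]\label{prop:support}
Let $s$ be a Selmer section of $V/k$. If there is a finite closed subscheme $D\subset C$ with $x_v\in D(k_v)$ for all $v$, then $s$ is geometric.
\end{prop}

The next lemma is a special case of a theorem of Porowski \cite{Por1}. We include a proof.

\begin{lem}\label{lem:reduction}
Let $C/k$ be a proper curve of genus at least two, $P\in C(k)$ and $s$ a Selmer section of $C/k$. Assume that $x_v$ and $P$ have the same reduction for all $v$ in a set $\Omega$ of places of good reduction of density one. Then $s=s_P$.
\end{lem}
\begin{proof}
Embed $C$ into its Jacobian $J$, sending $P$ to $0$. Let $p$ be a prime. The section $s$ defines a class $\xi\in \HH^1(k,T_pJ)$ whose restriction to $k_v$ is the Kummer class of $x_v$. For $v\in\Omega$ with $v\nmid p$, the point $x_v$ lies in the kernel of reduction. This kernel is uniquely $p$-divisible, so $\xi$ vanishes at $v$.

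The restriction of $\xi$ modulo $p^n$ to $k(J[p^n])$ is therefore a homomorphism that vanishes on the decomposition groups at a set of places of density one. It is zero by Chebotarev's theorem. Hence $\xi$ is inflated from $G=\Gal(k(J[p^\infty])/k)$. By Bogomolov \cite{Bog}, the group $G$ contains a homothety $h\neq1$ of $T_pJ$. Since $h$ is central, $h-1$ annihilates $\HH^1(G,T_pJ)$. Thus $\xi$ is torsion.

For $v\mid p$, the Kummer map $J(k_v)\to\HH^1(k_v,T_pJ)$ has finite kernel, so $x_v$ is a torsion point. As $p$ was arbitrary, this holds for every $v$. By Raynaud \cite{Ray}, the curve $C$ contains only finitely many torsion points of $J$. Proposition \ref{prop:support} gives $s=s_Q$ for some $Q\in C(k)$. The points $P$ and $Q$ agree modulo infinitely many primes, so they are equal.
\end{proof}

\subsection{Evaluating functions at sections}
Assume that $\mu_\ell\subset k$ and let $C/k$ be a proper curve of genus at least two. Let $f\in k(C)^\times$ be a function whose divisor is divisible by $\ell$. The normalization of $C$ in $k(C)[y]/(y^\ell-f)$ is a $\mu_\ell$-torsor over $C$. It defines a character $\chi_f\colon \pi_1(C)\to\mu_\ell$.

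\begin{defi}
The \textbf{Kummer class} of $f$ at a section $s$ of $C/k$ is
\[f(s):=\chi_f\circ s\in \HH^1(k,\mu_\ell)=k^\times/k^{\times\ell}.\]
\end{defi}

The class $f(s)$ is multiplicative in $f$, and for constant $f$ it is the class of that constant.

\begin{lem}\label{lem:classes}
Let $s$ be a Selmer section of $C/k$ and let $f,f_1,f_2\in k(C)^\times$ have divisors divisible by $\ell$.
\begin{enumerate}
\item If $x\in C(k_v)$ is sufficiently close to $x_v$ and is neither a zero nor a pole of $f$, then $f(s)=f(x)$ in $k_v^\times/k_v^{\times\ell}$.
\item If $f_1(s)=f_2(s)=1$, then $s$ lifts to a Selmer section of a finite \'etale cover $C'\to C$ such that $f_1$ and $f_2$ are $\ell$-th powers in $k(C')$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The restriction of $f(s)$ to $k_v$ is the class of the fibre of the torsor at $x_v$. The class of the fibre at $x\in C(k_v)$ is locally constant in $x$, and it equals $f(x)$ outside the zeros and poles of $f$.

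(2) The image of $s$ lies in the open subgroup $\ker\chi_{f_1}\cap\ker\chi_{f_2}$. Let $C'$ be the corresponding cover. It is geometrically connected because this subgroup surjects onto $\Gal_k$, and both torsors become trivial over it.
\end{proof}

\section{Infinite descent for Selmer sections}\label{sec:descent}
In this section $k$ satisfies (R). The normalization of $\nu$ gives $\nu(a-b)=1$ for distinct $a,b\in\mu_\ell$. These differences are units at all $v\neq\lambda$.

\subsection{Twisted Fermat curves}
For $c\in k^\times$ we set
\[C_c\colon X^\ell-Y^\ell=cZ^\ell,\qquad u=X/Y,\qquad S(c)=\{v\neq\lambda \mid v(c)\not\equiv0 \bmod \ell\}.\]
For $a\in\mu_\ell$ let $P_a=[a:1:0]$. The function $(u-a)/(u-b)$ has divisor $\ell P_a-\ell P_b$, so it can be evaluated at sections. Given a Selmer section $s$ of $C_c/k$, we write $u_v=u(x_v)\in\P^1(k_v)$.

\begin{lem}\label{lem:valuations}
Let $s$ be a Selmer section of $C_c/k$, let $a,b\in\mu_\ell$ be distinct and let $v\neq\lambda$. Modulo $\ell$ we have
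\[v\Big(\frac{u-a}{u-b}(s)\Big)\equiv
\begin{cases}
v(c)&\text{if }\bar u_v=a,\\
-v(c)&\text{if }\bar u_v=b,\\
0&\text{otherwise.}
\end{cases}\]
\end{lem}
\begin{proof}
By Lemma \ref{lem:classes} (1), we may compute at a point $[X:Y:Z]$ close to $x_v$ with $Z\neq0$. Scale it so that $\min(v(X),v(Y))=0$. For $a'\in\mu_\ell$, the factor $X-a'Y$ is a unit unless $\bar u_v=a'$. This happens for at most one $a'$. The product of all factors is $cZ^\ell$, so a non-unit factor has valuation $v(c)$ modulo $\ell$.
\end{proof}

\subsection{The descent step}
It is convenient to use the coordinate
\[w=\frac1{u-1},\qquad\text{and to put}\qquad w_a=\frac{1}{a-1}\quad\text{for }a\in\mu_\ell^*.\]
Then
\begin{equation}\label{eq:w}
w-w_a=\frac{1}{1-a}\cdot\frac{u-a}{u-1}\qquad\text{and}\qquad w_a+w_{a^{-1}}=-1.
\end{equation}
The elements $w_a$, and the differences $w_b-w_a$ for $a\neq b$, are units at all $v\neq\lambda$ and have $\nu$-valuation $-1$.

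\begin{defi}
A \textbf{descent map} of degree $d\in\{1,2\}$ is a rational function
\[g=\frac{\prod_{a\in A}(w-w_a)}{\prod_{b\in B}(w-w_b)}\in k(u),\]
where $A,B\subset\mu_\ell^*$ are disjoint sets with $d$ elements each. For $d=2$ we require that $A=\{a,a^{-1}\}$ and $B=\{b,b^{-1}\}$ for some $a,b$. The map of degree one with $A=\{a\}$ and $B=\{b\}$ is denoted by $g_{a,b}$.
\end{defi}

In both degrees, numerator and denominator differ by a constant. For $d=2$ this follows from \eqref{eq:w}. Evaluating at $w=w_b$, we find
\begin{equation}\label{eq:gminus1}
g-1=\frac{\varepsilon}{\prod_{b\in B}(w-w_b)},\qquad\text{where }\ \varepsilon=\prod_{a\in A}(w_b-w_a)\ \text{ for any }b\in B.
\end{equation}
The constant $\varepsilon$ is a unit at all $v\neq\lambda$, and $\nu(\varepsilon)=-d$. In particular, $g$ has good reduction $\bar g$ at every $v\neq \lambda$, and $\bar g$ takes the value $1$ only at $u=1$.

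\begin{defi}
A \textbf{Fermat pair} is a pair $\sigma=(c,s)$, where $c\in k^\times$ satisfies $\#S(c)\leq(\ell-5)/2$ and $s$ is a Selmer section of $C_c/k$. We write $S(\sigma)=S(c)$ and $u_v(\sigma)=u_v$. The \textbf{depth} of $\sigma$ is
\[\delta(\sigma)=\nu(u_\lambda-1)-(\ell+1),\]
which is $+\infty$ if $u_\lambda=1$. A descent map is \textbf{admissible} for $\sigma$ if $\bar u_v\notin A\cup B$ for all $v\in S(\sigma)$.
\end{defi}

There are $(\ell-1)/2$ sets $\{a,a^{-1}\}\subset\mu_\ell^*$, and each $v\in S(\sigma)$ excludes at most one of them. Hence every Fermat pair has an admissible descent map of degree two.

\begin{prop}\label{prop:step}
Let $\sigma$ be a Fermat pair of positive depth and $g$ an admissible descent map of degree $d$. Then there is a Fermat pair $\sigma'$ with the following properties.
\begin{enumerate}
\item For all $v$, we have $u_v(\sigma')^\ell=g(u_v(\sigma))$.
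\item We have $S(\sigma')=\{v\in S(\sigma)\mid \bar u_v(\sigma)=1\}$.
\item If $d=1$, then $\delta(\sigma')=\delta(\sigma)-\ell$. If $d=2$, then $\delta(\sigma')=2\delta(\sigma)$.
\item If $v\neq\lambda$ and $\bar u_v(\sigma')=1$, then $\bar u_v(\sigma)=1$.
\end{enumerate}
\end{prop}
\begin{proof}
Write $\sigma=(c,s)$. By \eqref{eq:w} and \eqref{eq:gminus1}, the divisors of $g$ and $g-1$ on $C_c$ are divisible by $\ell$.

Step 1: We show that $g(s)=1$.

Up to a constant which is a unit outside $\lambda$, the function $g$ is a product of $d$ functions $(u-a)/(u-b)$ with $a\in A$ and $b\in B$. By Lemma \ref{lem:valuations} and admissibility, the valuation of $g(s)$ is divisible by $\ell$ at every $v\neq\lambda$.

Put $m=\nu(u_\lambda-1)>\ell+1$. At the point $x_\lambda$ we have $\nu(w-w_b)=-m$, so \eqref{eq:gminus1} gives
\[\nu(g(u_\lambda)-1)=d(m-1)>\ell.\]
For $r>1$, the $\ell$-th power map is a bijection from $\{y\in k_\lambda\mid \nu(y-1)=r\}$ onto $\{y\in k_\lambda\mid \nu(y-1)=r+\ell-1\}$. Therefore $g(u_\lambda)=y^\ell$ for some $y\in k_\lambda$ with
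\begin{equation}\label{eq:root}
\nu(y-1)=d(m-1)-(\ell-1).
\end{equation}
If $m=\infty$, this holds with $y=1$. By Lemma \ref{lem:classes} (1), the class $g(s)$ is trivial at $\lambda$. The Kummer extension defined by $g(s)$ is thus unramified everywhere. It is trivial because $\ell$ does not divide the class number of $k$.

Step 2: We construct $\sigma'$.

Let $c'\in k^\times$ represent $(g-1)(s)$. By Lemma \ref{lem:classes} (2), the section $s$ lifts to a Selmer section of a finite \'etale cover $C'\to C_c$ which carries functions $h_1,h_2$ with
\[h_1^\ell=g\qquad\text{and}\qquad c'h_2^\ell=g-1.\]
The value of $h_1$ at the $\lambda$-adic local point of the lift is an $\ell$-th root of $g(u_\lambda)$. After multiplying $h_1$ by an element of $\mu_\ell$, we may assume that this value is $y$. Since $h_1^\ell-1=c'h_2^\ell$, we have a non-constant morphism
\[[h_1:1:h_2]\colon C'\longrightarrow C_{c'}.\]
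Let $s'$ be the image of the lift of $s$, and put $\sigma'=(c',s')$.

Step 3: We verify the properties.

Property (1) holds by construction. It implies (4), because $\bar g$ takes the value $1$ only at $u=1$. Property (3) follows from \eqref{eq:root}, whose right hand side is $m-\ell$ for $d=1$ and $2m-\ell-1$ for $d=2$.

Up to a constant which is a unit outside $\lambda$, the function $g-1$ equals $\prod_{b\in B}(u-1)/(u-b)$. Let $v\neq\lambda$. By Lemma \ref{lem:valuations} and admissibility, $v(c')\equiv d\,v(c)$ modulo $\ell$ if $\bar u_v(\sigma)=1$, and $v(c')\equiv0$ otherwise. This proves (2). In particular $S(c')\subset S(c)$, so $\sigma'$ is a Fermat pair.
\end{proof}

\subsection{Counting in the residue field}
The following lemma takes the place of the decreasing integer in the classical descent.

\begin{lem}\label{lem:counting}
Let $v\neq\lambda$ be a place such that $\F_v$ is a prime field. Let $U\subset\P^1(\F_v)\setminus\{1\}$ and put $U^\ell=\{t^\ell\mid t\in U\}$. If $\bar g_{a,b}(U)\subset U^\ell$ for all distinct $a,b\in\mu_\ell^*$, then $U$ is empty.
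\end{lem}
\begin{proof}
Each $\bar g_{a,b}$ is a bijection of $\P^1(\F_v)$, so
\[\#U=\#\bar g_{a,b}(U)\leq\#U^\ell\leq\#U.\]
Hence $\bar g_{a,b}(U)=U^\ell$ for all $a\neq b$, and $t\mapsto t^\ell$ is injective on $U$. In particular, $U$ is stable under $\bar g_{b,a}^{-1}\circ\bar g_{a,b}$.

The coordinate $w$ identifies $\P^1(\F_v)\setminus\{1\}$ with $\F_v$. In this coordinate, $\bar g_{b,a}^{-1}\circ\bar g_{a,b}$ is the reflection
\[w\longmapsto w_a+w_b-w.\]
Choose three distinct elements $a,b,b'\in\mu_\ell^*$. Composing the reflections for $(a,b)$ and $(a,b')$, we see that $U$ is stable under translation by $w_{b'}-w_b\neq0$. This translation acts transitively on the prime field $\F_v$. So if $U$ were non-empty, it would be all of $\P^1(\F_v)\setminus\{1\}$. It would then contain $a$ and $b$, which have the same $\ell$-th power. This contradicts injectivity.
\end{proof}

\begin{thm}\label{thm:oneplace}
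Let $\sigma=(c,s)$ be a Fermat pair of positive depth. Then $s=s_{P_1}$.
\end{thm}
\begin{proof}
Let $v\neq\lambda$ be a place such that $\F_v$ is a prime field. We claim that $\bar u_v(\sigma)=1$. If $v(c)=0$, this says that $x_v$ and $P_1$ have the same reduction. These places have density one, so the claim and Lemma \ref{lem:reduction} imply the theorem.

A \textit{descendant} of $\sigma$ is a Fermat pair of positive depth obtained from $\sigma$ by finitely many applications of Proposition \ref{prop:step}. We count $\sigma$ among its descendants. By Proposition \ref{prop:step} (4), it suffices to prove the claim for one descendant. Replacing $\sigma$ by a descendant with the smallest set $S$, we may assume that $S(\tau)=S(\sigma)$ for all descendants $\tau$.

Let $\tau$ be a descendant. An admissible map of degree two gives a descendant $\tau'$ of depth $2\delta(\tau)$. This has two consequences. First, for every $N$ there is a descendant of depth greater than $N$. Second, since $S(\tau')=S(\tau)$, Proposition \ref{prop:step} (2) shows that $\bar u_{v'}(\tau)=1$ for all $v'\in S(\tau)$. Thus every descent map is admissible for every descendant.

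Suppose now that $\bar u_v(\sigma)\neq1$. Then $\bar u_v(\tau)\neq1$ for all descendants $\tau$. For integers $N\geq0$, the sets
\[U_N=\{\bar u_v(\tau)\mid \tau\text{ is a descendant with }\delta(\tau)>N\}\subset\P^1(\F_v)\setminus\{1\}\]
are finite and non-empty, and they decrease with $N$. Hence they are equal to a fixed non-empty set $U$ for all large $N$. Applying Proposition \ref{prop:step} to the map $g_{a,b}$, we obtain
\[\bar g_{a,b}(U_{N+\ell})\subset (U_N)^\ell\]
for all $N\geq 0$ and all distinct $a,b\in\mu_\ell^*$. For large $N$ this reads $\bar g_{a,b}(U)\subset U^\ell$, contradicting Lemma \ref{lem:counting}.
\end{proof}

We identify $F_\ell$ with $C_1$ by $[X:Y:Z]\mapsto[X:-Y:-Z]$, so that $u=-X/Y$ on $F_\ell$. Any permutation of the coordinates gives another such identification. We call coordinates of a point of $F_\ell(k_\lambda)$ \textbf{primitive} if they are integral and one of them is a unit. Then at least two of them are units.

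\begin{cor}\label{cor:secondcase}
Let $s$ be a Selmer section of $F_\ell/k$ and let $[X:Y:Z]$ be primitive coordinates of $x_\lambda$. If $\nu(XYZ)>2$, then $s$ is the section of a trivial point.
\end{cor}
\begin{proof}
We may assume that $X$ and $Y$ are units and $\nu(Z)>2$. Then
\[\sum_{a\in\mu_\ell}\nu(u_\lambda-a)=\nu(u_\lambda^\ell-1)=\ell\,\nu(Z)>2\ell.\]
Some term $\nu(u_\lambda-a)$ is therefore greater than $1$. The other $\ell-1$ terms are then equal to $1$, so that $\nu(u_\lambda-a)>\ell+1$. After applying the automorphism $X\mapsto a^{-1}X$, we may assume that $a=1$. Now Theorem \ref{thm:oneplace} applies with $c=1$.
\end{proof}

\section{Selmer sections of the Fermat curve}\label{sec:fermat}
From now on, $k_0$ is a totally real number field in which $\ell$ is inert, and we assume that $\ell$ does not divide the class number of $k=k_0(\mu_\ell)$. Then $k$ is a CM field and $\lambda=(1-\zeta)$ is its only prime above $\ell$. In particular, $k$ satisfies (R). We write $K_0$ for the completion of $k_0$ at $\ell$ and $\F$ for its residue field.

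\subsection{Kummer's logarithmic derivatives}
We have $k_\lambda=K_0(\varpi)$ with $\varpi^{\ell-1}=-\ell$, and
\[\OO_{k_\lambda}/\ell=\F[\varpi]/(\varpi^{\ell-1}).\]
For $t\in\F_\ell^\times$, the automorphism of $k_\lambda/K_0$ with $\zeta\mapsto\zeta^t$ acts on this ring by $\varpi\mapsto t\varpi$. Complex conjugation $\iota$ corresponds to $t=-1$.

Every $\eta\in k_\lambda^\times$ is uniquely the product of a power of $\varpi$, a root of unity of order prime to $\ell$, and a unit $\eta_1\equiv1\bmod\varpi$. Using the truncated logarithm in $\F[\varpi]/(\varpi^{\ell-1})$, we write
\[\log\eta_1=\sum_{j=1}^{\ell-2}D_j(\eta)\,\varpi^j.\]
This defines homomorphisms $D_j\colon k_\lambda^\times/k_\lambda^{\times\ell}\to\F$. The automorphism attached to $t$ multiplies $D_j$ by $t^j$. Since it raises $a\in\mu_\ell$ to the $t$-th power, we have $D_j(a)=0$ for $2\leq j\leq\ell-2$. Moreover, $D_1$ is injective on $\mu_\ell$.

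\begin{lem}\label{lem:odd}
Let $\gamma\in k^\times$ have valuation divisible by $\ell$ at all $v\neq\lambda$. Then $D_j(\gamma)=0$ for all odd $j$ with $3\leq j\leq\ell-2$.
\end{lem}
\begin{proof}
Write $(\gamma)=\lambda^n\mathfrak a^\ell$. The ideal $\mathfrak a$ is principal, because $\lambda$ is principal and the class number is prime to $\ell$. Modulo $\ell$-th powers, we may therefore assume that $\gamma=(1-\zeta)^n\eta$ for a global unit $\eta$. Since $k$ is a CM field, $\eta/\iota(\eta)$ is a root of unity. So is $(1-\zeta)/\iota(1-\zeta)=-\zeta$. The roots of unity of $\ell$-power order in $k$ are those in $\mu_\ell$. We conclude that
\[2D_j(\gamma)=D_j(\gamma/\iota(\gamma))=0.\qedhere\]
\end{proof}

\begin{prop}\label{prop:local}
Let $(c,s)$ be a Fermat pair over $k$.
\begin{enumerate}
\item If $\nu(u_\lambda)=\nu(u_\lambda-1)=0$, then $u_\lambda\equiv-1\bmod\lambda$.
\item We have $\nu(u_\lambda)\notin\{1,2\}$.
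\item We have $\nu(u_\lambda-1)\neq\ell-1$.
\end{enumerate}
\end{prop}
\begin{proof}
There is nothing to prove if $u_\lambda\in\mu_\ell\cup\{\infty\}$, so we exclude this case. Let $M$ be the set of $a\in\mu_\ell$ such that $\bar u_v\neq a$ for all $v\in S(c)$. It has at least $\ell-(\ell-5)/2\geq5$ elements. For distinct $a,b\in M$, Lemma \ref{lem:valuations} shows that Lemma \ref{lem:odd} applies to the Kummer class of $(u-a)/(u-b)$ at $s$. By Lemma \ref{lem:classes} (1), the value
\[D_3(u_\lambda-a)=D_3(1-a^{-1}u_\lambda)\]
is therefore independent of $a\in M$. We compute it in $\F[\varpi]/(\varpi^4)$. In this ring $a^{-1}=\exp(i\varpi)$, where $i=D_1(a^{-1})$ takes at least five values as $a$ runs through $M$.

(1) Write $u_\lambda=r\exp(\alpha\varpi+\beta\varpi^2+\gamma\varpi^3)$ with $r\in\F\setminus\{0,1\}$ and $\alpha,\beta,\gamma\in\F$. Put
\[\theta=\frac r{r-1}\qquad\text{and}\qquad z=(i+\alpha)\varpi+\beta\varpi^2+\gamma\varpi^3.\]
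Then $1-a^{-1}u_\lambda=(1-r)\big(1+\theta(e^z-1)\big)$ and
\[\log\big(1+\theta(e^z-1)\big)=\theta z+\theta(1-\theta)\frac{z^2}2+\theta(1-\theta)(1-2\theta)\frac{z^3}6.\]
The coefficient of $\varpi^3$ is a polynomial in $i$ of degree at most three, and its coefficient of $i^3$ is $\theta(1-\theta)(1-2\theta)/6$. The polynomial takes the same value at five points, so it is constant. Since $\theta\neq0,1$, we obtain $\theta=1/2$, that is, $r=-1$.

(2) Suppose that $u_\lambda=\alpha\varpi+\beta\varpi^2+\gamma\varpi^3$ with $(\alpha,\beta)\neq(0,0)$. Then
\[a^{-1}u_\lambda=\alpha\varpi+(\beta+i\alpha)\varpi^2+\big(\gamma+i\beta+\tfrac12i^2\alpha\big)\varpi^3,\]
and hence
\[-D_3(1-a^{-1}u_\lambda)=\tfrac12\alpha\, i^2+(\beta+\alpha^2)\,i+\big(\gamma+\alpha\beta+\tfrac13\alpha^3\big).\]
This polynomial in $i$ is not constant, which is a contradiction.

(3) Suppose that $\nu(u_\lambda-1)=\ell-1$ and choose distinct $a,b\in M\setminus\{1\}$. By \eqref{eq:gminus1}, we have $\nu(g_{a,b}(u_\lambda)-1)=\ell-2$. Thus $D_{\ell-2}(g_{a,b}(u_\lambda))\neq0$. On the other hand, the valuation of $g_{a,b}(s)$ is divisible by $\ell$ at all $v\neq\lambda$ by Lemma \ref{lem:valuations}. Since $\ell-2$ is odd and at least $3$, this contradicts Lemma \ref{lem:odd}.
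\end{proof}

\subsection{The main theorem}
\begin{thm}\label{thm:main}
Every Selmer section of $F_\ell/k$ is the section of a trivial point.
\end{thm}
\begin{proof}
Let $s$ be a Selmer section and let $[X:Y:Z]$ be primitive coordinates of $x_\lambda$.

Case 1: All three coordinates are units. Then $X+Y$ is a unit, since $(X+Y)^\ell\equiv-Z^\ell$ modulo $\lambda$. Proposition \ref{prop:local} (1) with $u=-X/Y$ gives $X\equiv Y$ modulo $\lambda$. Permuting the coordinates, we also obtain $X\equiv Z$. Hence $3X^\ell\equiv0$ modulo $\lambda$, which is impossible as $\ell\neq3$.

Case 2: One coordinate, say $Z$, is not a unit. Then $X$ and $Y$ are units. Proposition \ref{prop:local} (2) with $u=-Z/Y$ gives $\nu(Z)\geq3$. By Corollary \ref{cor:secondcase}, the section $s$ comes from a trivial point.
\end{proof}

\begin{cor}\label{cor:covers}
Let $k'\subset k$ be a subfield and $V/k'$ a hyperbolic curve with a non-constant $k'$-morphism to $F_\ell$. Then the Selmer section conjecture holds for $V/k'$. In particular, every Selmer section of $V_\ell/k'$ is cuspidal.
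\end{cor}
\begin{proof}
Let $\varphi\colon C\to F_\ell$ be the extension of the morphism to the smooth completion of $V$, and let $s$ be a Selmer section of $V/k'$. Push $s$ forward to $F_\ell$ and base change to $k$. By Theorem \ref{thm:main}, all the points $\varphi(x_v)$ are trivial. The local points of $s$ thus lie in a finite subscheme of $C$, and $s$ is geometric by Proposition \ref{prop:support}. If $V=V_\ell$, the local points lie outside $V$, so $s$ is cuspidal.
\end{proof}

\begin{rem}
(1) Granting the $p$-adic section conjecture \cite{OAI}, every section of a proper curve $V/k'$ as in Corollary \ref{cor:covers} is Selmer, and hence rational. In particular, $F_\ell/k$ has exactly $3\ell$ sections. No other statement of this paper depends on \cite{OAI}.

(2) Besides $k_0=\Q$ with $\ell$ regular, the hypotheses hold for $\Q(\sqrt2)$ and $\Q(\sqrt3)$ with $\ell=5$, and for $\Q(\sqrt5)$ with $\ell=7$. In these cases $k$ has index two in $\Q(\mu_{40})$, $\Q(\mu_{60})$ and $\Q(\mu_{35})$ respectively, and these fields have class number one \cite[Theorem 11.1]{Was}.
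\end{rem}

\subsection{Fermat curves with a coefficient}
For $c\in k_0^\times$, the set $S(c)$ is still formed with the places of $k$.

\begin{thm}\label{thm:twists}
Let $c\in k_0^\times$. Assume that $\#S(c)\leq(\ell-5)/2$ and that neither $c$ nor $c/2$ is an $\ell$-th power in $K_0$. Then the only Selmer section of $X^\ell+Y^\ell=cZ^\ell$ over $k_0$ is the section of $[1:-1:0]$.
\end{thm}
\begin{proof}
Changing the sign of $Y$, we work with $C_c$ and the point $P_1$. Let $s$ be a Selmer section of $C_c/k_0$. Its base change $s_k$ gives a Fermat pair $(c,s_k)$ whose local point $x_\lambda=[X:Y:Z]$ is defined over $K_0$. Recall that every element of $1+\ell^2\OO_{K_0}$ is an $\ell$-th power in $K_0$.

Case 1: $\nu(u_\lambda)\neq0$. Then $X^\ell-Y^\ell$ is a non-zero $\ell$-th power in $K_0$. Hence so is $c$, contrary to the assumption.

Case 2: $\nu(u_\lambda)=\nu(u_\lambda-1)=0$. By Proposition \ref{prop:local} (1), we have $u_\lambda\equiv-1$ modulo $\ell$. Therefore
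\[c\,(Z/Y)^\ell=u_\lambda^\ell-1\equiv-2\bmod\ell^2.\]
Thus $c/2$ is an $\ell$-th power in $K_0$, contrary to the assumption.

Case 3: $\nu(u_\lambda-1)>0$. On $K_0^\times$, the valuation $\nu$ takes values in $(\ell-1)\Z$. Proposition \ref{prop:local} (3) gives
\[\nu(u_\lambda-1)\geq2(\ell-1)>\ell+1.\]
By Theorem \ref{thm:oneplace}, we have $s_k=s_{P_1}$. All local points of $s$ are therefore equal to $P_1$, and $s=s_{P_1}$ by Proposition \ref{prop:support}.
\end{proof}

\begin{rem}\label{rem:rational}
Let $k_0=\Q$, let $c>1$ be an integer and let $r$ be the product of the primes dividing $c$. A prime $q\neq\ell$ has order greater than $\log\ell/\log q$ modulo $\ell$. Hence
\[\#S(c)\leq(\ell-1)\frac{\log r}{\log\ell},\]
which is at most $(\ell-5)/2$ if $\ell\geq\max(13,r^3)$. For such $\ell$, Theorem \ref{thm:twists} applies as soon as $\ell$ is regular and $c^{\ell-1}\not\equiv1,\,2^{\ell-1}\bmod\ell^2$.
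\end{rem}

\end{document}
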